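\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}{Notation}
\newtheorem{question}{Question}
\newcommand{\dive}{\mathrm{div}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Gr}{\mathfrak G}
\newcommand{\Z}{\mathbb Z}

\title{Divergence, growth and amenability of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Superlinear divergence is usually a symptom of negative curvature, and comes with free subgroups and with random walks of positive speed. We study how much of this it forces. We construct a torsion group of intermediate growth whose divergence is not linear, so that one of its asymptotic cones has a cut point. In the other direction, we show that if all asymptotic cones of a group have cut points, then the group is virtually cyclic or grows at least as fast as $\exp(r^\beta)$ for every $\beta<1$. Such a group can nevertheless be amenable: we construct elementary amenable groups with a Morse element whose divergence, and even random divergence, is arbitrarily fast. This answers the finitely generated case of a question of Olshanskii, Osin and Sapir.
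\end{abstract}

\maketitle

\section{Introduction}

The divergence of a finitely generated group records how long a path has to be in order to go around a large ball. It is linear exactly when no asymptotic cone of the group has a cut point \cite{DMS}. This is the case for groups that satisfy a law and are not virtually cyclic \cite{DS}, for instance for solvable ones. The usual source of superlinear divergence is a Morse element, and every acylindrically hyperbolic group has one \cite{Sisto}. For groups with a suitable system of paths, non-linear divergence conversely implies that the group is acylindrically hyperbolic or virtually cyclic \cite{DSZ}. In general the picture is richer: there are torsion groups with cut points in all asymptotic cones \cite{OOS}, and Morse local-to-global groups with Morse elements that are not acylindrically hyperbolic \cite{AZ}.

Goldsborough and Sisto \cite{GS} showed that in an acylindrically hyperbolic group superlinear divergence is generic, in the sense that it is witnessed by the positions of two independent random walks. Their argument relies on a non-elementary action on a hyperbolic space. Since divergence is a quasi-isometry invariant, one would like to know what it implies with no action at hand; see \cite{GS21,CCHR} for results of this kind under stronger hypotheses. The most basic questions are whether non-linear divergence forces exponential growth, and whether superlinear divergence at all scales forces non-amenability. We answer both in the negative, and we show that something close to exponential growth does survive.

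We write $B(r)$ for the ball of radius $r$ about the identity, and $\dive(x,y,1;\delta)$ for the divergence of $x$ and $y$ with respect to the identity, see Definition \ref{defn:div}.

\begin{thm}\label{thm:intermediate}
There is a finitely generated, residually finite, torsion group $G$ of intermediate growth such that some asymptotic cone of $G$ has a cut point. Moreover, $|B(r)|\le \exp(r^{0.77})$ for infinitely many $r$, and there are elements $x_k$ with $|x_k|\to\infty$ such that for all $\delta\in(0,1)$
$$\dive(x_k^{-1},x_k,1;\delta)/|x_k|\to\infty.$$
\end{thm}

To our knowledge this is the first group of intermediate growth with non-linear divergence. Since its growth is subexponential, all finitely supported random walks on it have zero entropy, and the symmetric ones have zero speed. The next theorem shows that a group with such a growth bound cannot have cut points at all scales.

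\begin{thm}\label{thm:growth}
Let $G$ be a finitely generated group that is not virtually cyclic. Suppose that every asymptotic cone of $G$ has a cut point, as happens when $G$ contains a bi-infinite Morse geodesic. Then for every $\beta<1$ we have $|B(r)|\ge \exp(r^\beta)$ for all sufficiently large $r$.
\end{thm}

Olshanskii, Osin and Sapir constructed elementary amenable groups with an asymptotic cone that is a real tree. They asked whether a finitely generated amenable group, not virtually cyclic, can have cut points in \emph{all} its asymptotic cones \cite[Section 7]{OOS}. It can, and there is no restriction at all on how fast the divergence is.

\begin{thm}\label{thm:amenable}
Let $f:\mathbb R^+\to\mathbb R^+$ be non-decreasing. There is a one-ended group $G=\langle a,t\rangle$, which is an extension of a locally finite group by $\Z=\langle t\rangle$, with the following properties.
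\begin{enumerate}
\item For all sufficiently large $r$ and all $i,j\ge1$, every path from $t^{-i}$ to $t^j$ that avoids $B(r)$ has length at least $f(r)$.
\item If $(w_n),(z_n)$ are independent simple random walks on $G$, then for all $\delta\in(0,1)$
$$\mathbb P\big[\dive(w_n,z_n,1;\delta)\ge f(n)\big]\to1.$$
\end{enumerate}
In particular, if $f$ is superlinear then $t$ is a Morse element and all asymptotic cones of $G$ have cut points.
\end{thm}

So the conclusion of \cite[Theorem 1.2]{GS} can hold in an elementary amenable group. Our examples are limits of infinite sequences of groups, and we say nothing about the finitely presented case of the question in \cite{OOS}. We also leave open the following, which lies between Theorems \ref{thm:intermediate} and \ref{thm:growth}.

\begin{question}
Can a group of intermediate growth have cut points in all its asymptotic cones? Can one of its asymptotic cones be a real tree?
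\end{question}

The second part is asked in \cite[Section 7]{OOS}.

\subsection*{Outline}

In Section \ref{sec:bottlenecks} we introduce bottlenecks, a finite certificate for large divergence, and give a criterion for their existence. The criterion is a version of the geometric separation argument of \cite{Sisto}.

In Section \ref{sec:statements} we state the two main propositions. The first one, proved in Section \ref{sec:approx}, provides a group of intermediate growth that is a limit of groups with bottlenecks, all of which surject onto it. These cannot be taken to be virtually free, because of the uniform growth bound of \cite{BdlH}. We use right-angled Coxeter groups of infinite rank, extended by the Grigorchuk group and by finitary permutations. The growth estimate rests on the inverted orbits of Bartholdi and Erschler \cite{BE}. Perturbing a branch group by finite permutations goes back to the groups of non-uniform growth of Wilson \cite{Wilson} and Bartholdi \cite{Bartholdi}. We were also guided by the acylindrically hyperbolic groups with growth rates close to $1$ of Sauer and Schesler \cite{SS}, although we do not use their results.

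The second proposition, proved in Section \ref{sec:counting}, says that cut points make the growth function almost supermultiplicative. It is an analogue, with no group action, of the extension lemma for contracting elements \cite{Yang}.

In Section \ref{sec:main_proof} we deduce Theorems \ref{thm:intermediate} and \ref{thm:growth}; for the former we use diagonal products as in the work of Kassabov and Pak \cite{KP}. Section \ref{sec:amenable} contains the proof of Theorem \ref{thm:amenable}. The groups there are a variant of the amenable groups of \cite{OOS}. The new observation is that the edge groups at each stage are fixed one stage earlier.

\section{Bottlenecks}\label{sec:bottlenecks}

\subsection{Definitions}

A \emph{marked group} is a group with a finite ordered generating tuple, and a \emph{morphism} of marked groups is a homomorphism matching the tuples. Word length is denoted $|\cdot|$, balls are closed, and paths are edge paths in the Cayley graph.

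\begin{defn}\label{defn:div}
For $0<\delta<1$, let $\dive(x,y,1;\delta)$ be the infimum of the lengths of the paths from $x$ to $y$ that avoid $B(\delta\min\{|x|,|y|\})$.
\end{defn}

\begin{defn}
Let $K\ge1$. An element $x$ is a \emph{$K$-bottleneck} if $|x|\ge K$ and every path from $x^{-1}$ to $x$ of length at most $K|x|$ meets $B(|x|/K)$.
\end{defn}

\begin{lemma}\label{lem:cut}
Suppose that $G$ has a $k$-bottleneck $x_k$ for every $k\in\mathbb N$. Then we have $\dive(x_k^{-1},x_k,1;\delta)/|x_k|\to\infty$ for all $\delta$, and some asymptotic cone of $G$ has a cut point.
\end{lemma}

\begin{proof}
The first claim is immediate. For the second, take a cone with scaling factors $|x_k|$ and basepoint $o$. The sequences $(x_k^{-1})$ and $(x_k)$ define points at distance $1$ from $o$. Suppose that they are joined by a path missing $o$, say at distance at least $c>0$ from $o$. Choose finitely many points along it, with consecutive ones less than $c/4$ apart, and join their representatives by geodesics. For infinitely many $k$ this gives a path from $x_k^{-1}$ to $x_k$ that avoids $B(c|x_k|/2)$ and has length at most $C|x_k|$, with $C$ independent of $k$. This is impossible for large $k$.
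\end{proof}

\subsection{Marked groups}

Two marked groups are \emph{$\rho$-close} if the same words of length at most $\rho$ are trivial in both. In that case a word of length at most $\rho/2$ represents elements of the same length in both groups, and the balls of radius $\rho/2$ have the same size. We write $M_n\to M$ if for each $\rho$ all but finitely many $M_n$ are $\rho$-close to $M$. The \emph{diagonal product} $\bigotimes_i M_i$ is the marked group in which a word is trivial if and only if it is trivial in every $M_i$. It is a subgroup of $\prod_i M_i$.

\begin{lemma}\label{lem:stable}
If $M$ has a $K$-bottleneck, then there is $\rho$ such that every marked group $\rho$-close to $M$ has a $K$-bottleneck.
\end{lemma}

\begin{proof}
Represent the bottleneck by a geodesic word $x$, and let $\rho=2(K+2)|x|$. The definition only involves the lengths of the elements represented by words with at most $(K+2)|x|$ letters.
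\end{proof}

\subsection{A criterion}

\begin{lemma}\label{lem:criterion}
Let $E$ be a marked group. Suppose that there are an element $g\in E$, a subgroup $C\le E$ and a subset $H\subseteq E$ such that:
\begin{enumerate}
\item $1\notin H$, $g\in H$, $gH\subseteq H$, and $|g^N|\ge N$ for all $N\geq 0$;
\item every edge with exactly one endpoint in $H$ has both endpoints in $C$;
\item $C\cap gCg^{-1}$ is finite.
\end{enumerate}
If $\tilde E\to E$ is a morphism with finite kernel, then $\tilde E$ has a $K$-bottleneck for every $K$.
\end{lemma}

\begin{proof}
Let $L=|g|$ and $\ell=4K^2L^2$. For $u\in E$, if $y,y'\in C$ and $yu,y'u\in gC$, then $y'y^{-1}\in C\cap gCg^{-1}$. Hence the set
$$\{y\in C: yu\in gC\text{ for some }u\in B(\ell)\}$$
is finite, say contained in $B(R)$. Let $c$ bound the lengths of the elements in the kernel of $\tilde E\to E$. Choose $N\ge 2KL$ with $N/2K-c>R$. Let $x=\tilde g^N$, where $\tilde g$ is a lift of $g$ of length $L$, so that $N\le|x|\le NL$.

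Take a path from $x^{-1}$ to $x$ avoiding $B(|x|/K)$. Its image in $E$ joins $g^{-N}$ to $g^N$ and avoids $B(N/K-c)$. The sets $g^mH$ decrease with $m$, and $g^j\in g^mH$ if and only if $j>m$. So for $0\le m<N$ the image path enters $g^mH$ at some first time $t_m$, and $t_m\le t_{m+1}$. By (2), the vertex $x_m$ reached at time $t_m$ lies in $g^mC$.

If $t_{m+1}-t_m\le\ell$, then $g^{-m}x_m$ belongs to the finite set above, so $|x_m|\le mL+R$. This is impossible for $m< N/2KL$. Hence the path has length greater than $\lfloor N/2KL\rfloor\,\ell\ge KLN\ge K|x|$.
\end{proof}

\section{Statements of main propositions}\label{sec:statements}

Theorem \ref{thm:intermediate} will use the following proposition only through its statement.

\begin{prop}\label{prop:approx}
There are marked groups $\Gamma$ and $E_n$, $n\ge1$, with six generators, such that:
\begin{enumerate}
\item $\Gamma$ is an infinite torsion group, and $|B_\Gamma(r)|\le\exp(r^{0.769})$ for all large $r$;
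\item there are morphisms from $E_n$ onto $\Gamma$, and $E_n\to\Gamma$ as $n\to\infty$;
\item each $E_n$ is a limit of finite marked groups;
\item each $E_n$ satisfies the hypotheses of Lemma \ref{lem:criterion}.
\end{enumerate}
\end{prop}

Theorem \ref{thm:growth} will follow by iterating the next inequality.

\begin{prop}\label{prop:supermult}
Let $G$ be as in Theorem \ref{thm:growth} and let $0<\epsilon<1/2$. Then for all sufficiently large $r$
$$|B(r)|^2\le \frac{20}{\epsilon}\,|B(3\epsilon r)|\,\big|B\big((2+2\epsilon)r\big)\big|.$$
\end{prop}

We will use the following consequence of two known results.

\begin{lemma}\label{lem:doubling}
If $G$ is as in Theorem \ref{thm:growth}, then $|B(2r)|/|B(r)|\to\infty$.
\end{lemma}

\begin{proof}
If the ratio is bounded along a sequence of radii going to infinity, then $G$ is virtually nilpotent by \cite[Corollary 11.2]{BGT}. In particular $G$ satisfies a law. But a group that satisfies a law and has a cut point in an asymptotic cone is virtually cyclic \cite[Section 6]{DS}.
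\end{proof}

\section{Proof of Proposition \ref{prop:approx}}\label{sec:approx}

\subsection{The limit group}

The first Grigorchuk group $\Gr=\langle a,b,c,d\rangle$ acts on infinite binary sequences. The generator $a$ changes the first letter, and
\begin{align*}
b(0\xi)&=0a(\xi), & c(0\xi)&=0a(\xi), & d(0\xi)&=0\xi,\\
b(1\xi)&=1c(\xi), & c(1\xi)&=1d(\xi), & d(1\xi)&=1b(\xi).
\end{align*}
Let $V=\{1,b,c,d\}$, a subgroup, and let $o=111\cdots$. The orbit $X$ of $o$ consists of the sequences with finitely many zeros. A \emph{cylinder} of level $n$ is the set of all points of $X$ with a given prefix of length $n$.

We recall from \cite[Chapter VIII]{dlH} that $\Gr$ is an infinite torsion group, that it permutes the cylinders of each level transitively, and that all sufficiently deep sections of an element lie in $\{1,a,b,c,d\}$. The last fact and the recursion above give:
\begin{equation}\label{eq:germ}
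\text{if $g\in\Gr$ fixes $o$, then $g$ agrees with an element of $V$ on a cylinder containing $o$.}
\end{equation}
We also need the following.

\begin{thm}[\cite{BE}]\label{thm:BE}
In the group $(\bigoplus_X\Z/2)\rtimes\Gr$, generated by $a,b,c,d$ and the lamp at $o$, the ball of radius $r\ge1$ has at most $\exp(Cr^\alpha)$ elements, where $C$ is a constant and $\alpha=0.767\ldots$
\end{thm}

\begin{notation}
Add a point $*$ to $X$, fixed by $\Gr$, and let $\tau$ be the transposition $(o\ *)$. Let $\Lambda$ be the group of permutations of $X\sqcup\{*\}$ generated by $\Gr$ and $\tau$. Non-trivial elements of $\Gr$ move infinitely many points, so $\Lambda=\Sym_{\mathrm{fin}}(X\sqcup\{*\})\rtimes\Gr$. We write $\bar g$ for the image in $\Gr$ of $g\in\Lambda$. Set
$$\Gamma=\Big(\bigoplus_X\Z/2\Big)\rtimes\Lambda,$$
where $g\in\Lambda$ permutes the lamps via $\bar g$. We mark $\Gamma$ by $a,b,c,d,\tau$ and the lamp $s$ at $o$.
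\end{notation}

\begin{proof}[Proof of Proposition \ref{prop:approx}(1)]
The group $\Gamma$ is an extension of a locally finite group by $\Gr$, so it is an infinite torsion group.

Consider a word of length $r$. Let $g_0,\dots,g_r$ be the images of its prefixes in $\Gr$, and let $O=\{g_0o,\dots,g_ro\}$. The word equals a product of elements $g_isg_i^{-1}$ and $g_i\tau g_i^{-1}$, followed by $g_r$. So its value is determined by the pair $(O,g_r)$, a subset of $O$ and a permutation of $O\sqcup\{*\}$.

For every $O'\subseteq O$, the element $(1_{O'},g_r)$ of the group in Theorem \ref{thm:BE} has length at most $2r+1$. Hence both $2^{|O|}$ and the number of possible pairs $(O,g_r)$ are at most $\exp(C(2r+1)^\alpha)$. It follows that $|B_\Gamma(r)|\le\exp(C'r^\alpha\log r)$ for $r\ge2$.
\end{proof}

\subsection{The approximating groups}

Let $C_n$ be the cylinder with prefix $1^n0$. These cylinders are pairwise disjoint, and each is preserved by $V$. Define subgroups of $\Lambda$ by
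$$P=\{g:\bar go=o\},\qquad P_n=\{g\in P: g\text{ agrees on $C_n$ with an element of }V\}.$$
Let $I_n=\Lambda/P_n$. For $i=gP_n$ we set $C(i)=gC_n$, which is a well-defined subset of $X\sqcup\{*\}$.

\begin{defn}
Two elements $i,j\in I_n$ \emph{conflict} if $C(i)\cap C(j)\ne\emptyset$ and $C(i)\ne C(j)$. Let $W_n$ be the right-angled Coxeter group with generators $s_i$, $i\in I_n$, where $s_i$ and $s_j$ commute unless $i$ and $j$ conflict. Let
$$E_n=W_n\rtimes\Lambda,$$
marked by $a,b,c,d,\tau$ and $s=s_{i_0}$, where $i_0$ is the trivial coset.
\end{defn}

The point of the definition is that short words only see cylinders of a single level, which never conflict, while long words can move a single point from one cylinder into another.

Any word in the generators can be rewritten, without using any relation, as
\begin{equation}\label{eq:form}
(g_1sg_1^{-1})\cdots(g_ksg_k^{-1})\,g,
\end{equation}
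where $g$ and the $g_l$ are words in $a,b,c,d,\tau$. In $E_n$ the $l$-th factor is the generator of $W_n$ indexed by $g_lP_n$.

\begin{proof}[Proof of Proposition \ref{prop:approx}(2)]
Since $P_n\le P$, we can send the generator indexed by $gP_n$ to the lamp at $\bar go$. This defines a morphism from $E_n$ onto $\Gamma$.

It remains to show that a word \eqref{eq:form} that is trivial in $\Gamma$ is trivial in $E_n$ for large $n$. Triviality in $\Gamma$ means that $g=1$ in $\Lambda$ and that every coset of $P$ occurs an even number of times among the $g_lP$. A finitary permutation is the identity on $C_n$ for large $n$, so any given $h\in\Lambda$ agrees with $\bar h$ on $C_n$ for large $n$. This has two consequences for large $n$. First, by \eqref{eq:germ}, $g_lP=g_{l'}P$ implies $g_lP_n=g_{l'}P_n$. Second, all the sets $g_lC_n$ are cylinders of level $n+1$, so any two are equal or disjoint. Hence the factors in \eqref{eq:form} commute and cancel in pairs.
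\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}(3)]
Fix $n$. For $m>n+1$, repeat the definition of $E_n$ with the following replacements:
\begin{itemize}
\item $X$ is replaced by $X_m=\{0,1\}^m$, and $o$ by $1^m$;
\item $\Gr$ is replaced by its image $\Gr_m$ in $\Sym(X_m)$;
\item $\Lambda$ is replaced by the abstract semidirect product $\Sym(X_m\sqcup\{*\})\rtimes\Gr_m$, with its natural action on $X_m\sqcup\{*\}$.
\end{itemize}
The resulting marked group $E_{n,m}$ has a finitely generated Coxeter group as a subgroup of finite index, so it is residually finite. Thus it suffices to show that $E_{n,m}\to E_n$ as $m\to\infty$.

Whether \eqref{eq:form} is trivial depends only on which of the four conditions
$$h=1,\qquad h\in P_n,\qquad hC_n=C_n,\qquad hC_n\cap C_n\neq\emptyset$$
hold for the finitely many words $h=g$ and $h=g_l^{-1}g_{l'}$. Write $h=\bar h\sigma$ with $\sigma$ finitary. In $\Lambda$, the four conditions are respectively equivalent to:
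\begin{itemize}
\item $\bar h=1$ and $\sigma=1$;
\item $\bar h$ fixes $o$ and agrees on $C_n$ with an element of $V$, and $\sigma$ fixes $C_n$ pointwise;
\item both $\bar h$ and $\sigma$ preserve $C_n$;
\item $\bar h$ preserves $C_n$, or $\sigma$ moves a point of $C_n$ into the cylinder $\bar h^{-1}C_n$.
\end{itemize}
For large $m$, truncation to length $m$ is injective on the finitely many points involved in $\sigma$, and the word $h$ evaluates at level $m$ to the product of the truncations of $\bar h$ and $\sigma$. Two elements of $\Gr$ that differ somewhere on $C_n$ differ on a whole subcylinder, hence on unboundedly many points of $X_m$, whereas $\sigma$ moves boundedly many. So for large $m$ the same equivalences hold at level $m$, and the listed statements have the same truth values there.
\end{proof}

\subsection{Bottlenecks in the approximating groups}

We fix $n$ and write $W=W_n$, $E=E_n$ and $I=I_n$.

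\begin{lemma}\label{lem:walk}
There is a sequence $i_0,i_1,\dots,i_k=i_0$ in $I$, with $k\geq 2$, such that:
\begin{enumerate}
\item consecutive terms conflict;
\item every $j\in I$ conflicts with some term;
\item only finitely many elements of $\Lambda$ fix all the terms.
\end{enumerate}
\end{lemma}

\begin{proof}
For each cylinder $Z$ of level $n+1$ choose $g_Z\in\Gr$ with $g_ZC_n=Z$, taking $g_{C_n}=1$, and choose a point $z\in Z$. Let $i_Z=g_ZP_n$ and $i'_Z=(z\ *)\,i_Z$. Then
$$C(i_Z)=Z,\qquad C(i'_Z)=(Z\setminus\{z\})\cup\{*\}.$$
So $i_Z$ conflicts with $i'_Z$, and $i'_Z$ conflicts with $i'_{Y}$ for $Y\ne Z$. Hence there is a closed sequence based at $i_0$ that satisfies (1) and contains all the $i_Z$ and $i'_Z$.

For any $j\in I$, the set $C(j)$ differs from some such cylinder $Z$ in finitely many points. It therefore meets both $C(i_Z)$ and $C(i'_Z)$, and it is not equal to both. This gives (2). An element fixing $i_Z$ agrees on $Z$ with one of the four elements of $g_ZVg_Z^{-1}$. The cylinders cover $X$, and an element of $\Lambda$ is determined by its restriction to $X$. This gives (3).
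\end{proof}

For $J\subseteq I$ let $W_J=\langle s_j:j\in J\rangle$, and let $\st(i)$ be the set of all $j$ that do not conflict with $i$, including $i$ itself. We say that $w\in W$ \emph{begins} (or \emph{ends}) with $s_i$ if some reduced word for $w$ does. We use the following standard facts, see \cite{Davis} and \cite[Chapter 2]{AB}. They hold in infinite rank, as each instance takes place in a subgroup $W_J$ with $J$ finite.
\begin{itemize}
\item[(W1)] A word whose consecutive letters conflict is the only reduced word for its value.
\item[(W2)] If $w$ begins with $s_i$ and $j$ conflicts with $i$, then $w$ does not begin with $s_j$, and so $s_jw$ does.
\item[(W3)] Exactly one of $w$ and $ws_j$ begins with $s_i$ if and only if $ws_jw^{-1}=s_i$.
\item[(W4)] Distinct generators are not conjugate, and the centraliser of $s_i$ in $W$ is $W_{\st(i)}$.
\item[(W5)] Each double coset $W_JwW_J$ contains exactly one element $u$ that neither begins nor ends with a generator of $W_J$. For this element, $W_J\cap uW_Ju^{-1}$ is generated by those $s_j$, $j\in J$, that commute with $u$.
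\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:approx}(4)]
With the sequence of Lemma \ref{lem:walk}, let $u=s_{i_1}\cdots s_{i_{k-1}}$ and $g=su$. Let $C$ be the centraliser of $s$ in $E$, and let
$$H=\{wh: w\in W,\ h\in\Lambda,\ w\text{ begins with }s\}.$$
We check the three hypotheses of Lemma \ref{lem:criterion}.

(1) Clearly $1\notin H$, and $g\in H$ by (W1). Applying (W2) $k$ times gives $gH\subseteq H$. Right multiplication by a generator of $\Lambda$ does not change the component $w$ of $x=wh$, while $xs=ws_{hi_0}h$. So $|x|$ is at least the length of $w$ in $W$. By (W1), $|g^N|\ge kN$.

(2) By the same formulas, an edge with exactly one endpoint in $H$ has the form $(x,xs)$. By (W3) we then have $xsx^{-1}=ws_{hi_0}w^{-1}=s$, so both endpoints are in $C$.

(3) Let $J=\st(i_0)$. By (W4) we have $C=W_J\rtimes P_n$. As $s\in C$, it suffices to show that $C\cap uCu^{-1}$ is finite. Let $wh$ be an element of this intersection, with $w\in W_J$ and $h\in P_n$, and put $u'=huh^{-1}=s_{hi_1}\cdots s_{hi_{k-1}}$. Then
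$$u^{-1}(wh)u=(u^{-1}wu')h\in C,$$
so $u^{-1}wu'\in W_J$. Thus $u$ and $u'$ lie in the same double coset of $W_J$. The first and last letters of both words conflict with $i_0=hi_0$. By (W1) and (W5) we get $u=u'$, and by (W1) again $h$ fixes every $i_l$. This leaves finitely many possibilities for $h$.

Now $w\in W_J\cap uW_Ju^{-1}$. If $j\in J$ and $s_j$ commutes with $u$, then by (W4) $j$ conflicts with none of the $i_l$, contradicting Lemma \ref{lem:walk}(2). So $w=1$ by (W5).
\end{proof}

\section{Proof of Proposition \ref{prop:supermult}}\label{sec:counting}

Suppose that the inequality fails for a sequence $r_n\to\infty$. Fix a non-principal ultrafilter $\omega$, and let $\mathcal C$ be the asymptotic cone of $G$ with scaling factors $r_n$ and basepoint $o$. The group $\mathbf G$ of all sequences $(g_n)$ with $|g_n|=O(r_n)$ acts transitively on $\mathcal C$ by isometries. Hence $o$ is a cut point. Since $\mathcal C$ is geodesic, the components of $\mathcal C\setminus\{o\}$ are open and path-connected.

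\begin{lemma}\label{lem:cover}
For every component $U$ of $\mathcal C\setminus\{o\}$ there are $g,h\in\mathbf G$, each moving $o$ by less than $\epsilon$, such that $gU\cup hU=\mathcal C$.
\end{lemma}

\begin{proof}
Let $S=\{g\in\mathbf G: d(o,go)<\epsilon,\ o\in gU\}$, and for $g\in S$ let $D_g=\mathcal C\setminus gU$. The set $D_g$ is connected, since it contains a geodesic from each of its points to $go$. Suppose that the lemma fails, so that any two of these sets intersect.

Let $g,h\in S$. If $ho\notin D_g$, then $D_g$ lies in a single component of $\mathcal C\setminus\{ho\}$. That component is not $hU$, because $D_g$ meets $D_h$. So $go\in D_h$. We conclude that $ho\in D_g$ or $go\in D_h$. In either case one of $go,ho$ lies on every path from $o$ to the other. Therefore the function $d(o,\cdot)$ embeds the set $So$ isometrically in $\mathbb R$.

Choose a point $q=(q_n)$ in $U$ and $\rho>0$ such that the closed ball of radius $\rho$ about $q$ is contained in $U$ and in the open ball of radius $\epsilon$ about $o$. Let $Y_n=q_nB(\rho r_n)$. If $y=(y_n)$ with $y_n\in Y_n$, then $y^{-1}\in S$, and $d(o,y^{-1}o)=d(o,yo)$ lies within $\rho$ of $d(o,q)$. So the ultralimit of the sets $Y_n^{-1}$ is isometric to a subset of an interval of length $2\rho$, and it is covered by five open balls of radius $\rho/2$. It follows that for $\omega$-almost all $n$ the set $Y_n^{-1}$ is covered by five balls of radius $\rho r_n/2$. Hence
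$$|B(\rho r_n)|=|Y_n^{-1}|\le5\,|B(\rho r_n/2)|,$$
contradicting Lemma \ref{lem:doubling}.
\end{proof}

Let $U\ne U'$ be components of $\mathcal C\setminus\{o\}$. By Lemma \ref{lem:cover} there are $a_1,a_2,b_1,b_2\in\mathbf G$, each moving $o$ by less than $\epsilon$, with
$$a_1U\cup a_2U=\mathcal C=b_1U'\cup b_2U'.$$
Write $a_i=(a_{i,n})$ and $b_j=(b_{j,n})$.

\begin{lemma}\label{lem:concatenate}
For $\omega$-almost all $n$ the following holds. For all $x,y\in B(r_n)$ there are $i,j$ such that every geodesic from $1$ to $xa_{i,n}b_{j,n}^{-1}y$ passes within $2\epsilon r_n$ of $x$.
\end{lemma}

\begin{proof}
Otherwise, for $\omega$-almost all $n$ choose a pair $x_n,y_n$ for which this fails, together with an offending geodesic for each $(i,j)$. Let $x,y\in\mathbf G$ be the resulting sequences. Choose $i,j$ with $x^{-1}o\in a_iU$ and $yo\in b_jU'$. Then $o\in xa_iU$ and $xa_ib_j^{-1}yo\in xa_iU'$. So the limit of the offending geodesics for $(i,j)$ passes through $xa_io$. This point is at distance less than $\epsilon$ from $xo$, a contradiction.
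\end{proof}

Take a large $n$ for which Lemma \ref{lem:concatenate} holds and $a_{i,n},b_{j,n}\in B(\epsilon r_n)$, and write $r=r_n$. For each $z\in B((2+2\epsilon)r)$ fix a geodesic from $1$ to $z$, and mark at most $5/\epsilon$ points on it so that every point of the geodesic is within $\epsilon r$ of a marked one.

To a pair $x,y\in B(r)$ associate indices $i,j$ as in the lemma and the element $z=xa_{i,n}b_{j,n}^{-1}y$. The pair is determined by $(z,i,j,x)$, and $x$ lies within $3\epsilon r$ of a marked point on the geodesic to $z$. Therefore
$$|B(r)|^2\le \big|B\big((2+2\epsilon)r\big)\big|\cdot4\cdot\frac5\epsilon\,|B(3\epsilon r)|.$$
This contradicts the choice of the $r_n$, and proves Proposition \ref{prop:supermult}. \qed

\section{Proofs of Theorems \ref{thm:intermediate} and \ref{thm:growth}}\label{sec:main_proof}

\begin{proof}[Proof of Theorem \ref{thm:intermediate}]
We choose finite marked groups $Q_k$ and integers $r_k,\rho_k$ inductively, starting with $\rho_0=1$. Suppose that $Q_1,\dots,Q_{k-1}$ have been chosen, and let $M_k$ be their diagonal product, a finite group (trivial if $k=1$). Using the four parts of Proposition \ref{prop:approx}, proceed as follows.
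\begin{itemize}
\item Choose $r_k\ge\rho_{k-1}$ such that $|M_k|\,|B_\Gamma(r_k)|\le\exp(r_k^{0.77})$.
\item Choose $n_k$ such that $E_{n_k}$ is $2r_k$-close to $\Gamma$.
\item The morphism $M_k\otimes E_{n_k}\to E_{n_k}$ has finite kernel. By Lemmas \ref{lem:criterion} and \ref{lem:stable}, there is $\rho_k\ge2r_k$ such that every marked group $\rho_k$-close to $M_k\otimes E_{n_k}$ has a $k$-bottleneck.
\item Choose a finite marked group $Q_k$ that is $\rho_k$-close to $E_{n_k}$.
\end{itemize}
Let $G=\bigotimes_kQ_k$. It is residually finite by construction.

For $j\ge k$ the group $Q_j$ is $2r_k$-close to $\Gamma$. So $G$ is $2r_k$-close to $M_k\otimes\Gamma$, and
$$|B_G(r_k)|\le|M_k|\,|B_\Gamma(r_k)|\le\exp(r_k^{0.77}).$$
Since the growth function is submultiplicative and $r_k\to\infty$, the growth of $G$ is subexponential.

As $Q_k\to\Gamma$, the group $\Gamma$ is a quotient of $G$, so $G$ is infinite. Every word has a power that is trivial in $\Gamma$, hence in all but finitely many $Q_k$, and a further power is then trivial in $G$. So $G$ is an infinite torsion group. By Gromov's theorem its growth is not polynomial.

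Finally, $Q_k$ is $\rho_k$-close to $E_{n_k}$, and for $j>k$ the group $Q_j$ is $\rho_k$-close to $\Gamma$, which is a quotient of $E_{n_k}$. Therefore $G$ is $\rho_k$-close to $M_k\otimes E_{n_k}$, and it has a $k$-bottleneck. We conclude by Lemma \ref{lem:cut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Fix a small $\epsilon>0$. Let $\lambda=2+2\epsilon$, and let $m$ be the largest integer with $\lambda^{-m}\ge3\epsilon$; we may assume $m\ge2$. Put $v_k=\log|B(\lambda^k)|$ and $c=\log(20/\epsilon)$. By Proposition \ref{prop:supermult}, for large $k$ we have
$$v_{k+1}\ge2v_k-v_{k-m}-c.$$
Setting $e_k=v_{k+1}-v_k-c$, this gives
$$e_k\ge e_{k-1}+\dots+e_{k-m}+(m-2)c\ge e_{k-1}+\dots+e_{k-m}.$$
By Lemma \ref{lem:doubling} we have $e_k\to\infty$, so the $e_k$ are eventually positive. Let $\theta$ be the positive root of $\theta^m=1+\theta+\dots+\theta^{m-1}$. By induction there is $c'>0$ with $e_k\ge c'\theta^k$ for all large $k$. Hence there is $c''>0$ with
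$$\log|B(r)|\ge c''\,r^{\log\theta/\log\lambda}$$
for all large $r$. As $\epsilon\to0$ we have $m\to\infty$, so both $\theta$ and $\lambda$ tend to $2$, and the exponent tends to $1$.
\end{proof}

\section{Proof of Theorem \ref{thm:amenable}}\label{sec:amenable}

In this section all groups are marked by an involution $a$ and an element $t$, and we write $a_i=t^iat^{-i}$. Simple random walk is driven by the uniform measure on $\{a,t,t^{-1}\}$. Let $\mathcal L=\Z/2\wr\Z$, with its usual marking.

\subsection{The construction}

We construct marked groups $G_k$, each mapping onto $\mathcal L$, of the form
$$G_k=\langle A_k,t\mid ta_it^{-1}=a_{i+1},\ 0\le i<k\rangle,$$
an HNN extension of a finite group $A_k=\langle a_0,\dots,a_k\rangle$. We start with $G_0=\Z/2*\Z$.

Given $G_k$, let $A_k'=tA_kt^{-1}$ and $H_k=\langle A_k,A'_k\rangle\le G_k$. Then $G_k$ is also the HNN extension of $H_k$ in which $t$ conjugates $A_k$ to $A'_k$. Indeed, the natural homomorphisms between the two groups fix the generators $a,t$, so they are mutually inverse. Let $D_k$ be the largest length in $G_k$ of an element of $A_k\cup A_k'$.

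Let $\rho_k\ge D_k$ be an integer, to be specified below, with $\rho_k>\rho_{k-1}$ if $k\geq1$. The group $G_k$ is virtually free, hence residually finite. Choose a finite quotient $F_k$ of $G_k$ in which the ball of radius $\rho_k$ embeds, and which maps onto $\Z/2\wr\Z/(k+2)$ as a marked group. Let $A_{k+1}$ be the image of $H_k$ in $F_k$. Both $A_k$ and $A'_k$ embed in $A_{k+1}$, and we let $G_{k+1}$ be the corresponding HNN extension of $A_{k+1}$.

We have morphisms $G_k\to G_{k+1}\to F_k$, so the first one is injective on the ball of radius $\rho_k$. Also, $A_{k+1}$ maps onto $(\Z/2)^{k+2}$, with the $a_i$ going to a basis, so $G_{k+1}$ maps onto $\mathcal L$.

Let $G$ be the direct limit of the $G_k$. A word of length at most $\rho_k$ that is trivial in $G$ is trivial in $G_k$. The kernel of $G\to\Z$ is generated by the $a_i$, and any finitely many of them lie in a conjugate of some $A_k$. So the kernel is locally finite and $G$ is elementary amenable. As $G$ maps onto $\mathcal L$, it is not virtually cyclic, and being amenable it is one-ended.

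Let $\mathcal T_k$ be the Bass--Serre tree of $G_k$ with vertices $gH_k$, and let $\mathcal T_k'$ be the Bass--Serre tree of $G_{k+1}$ with vertices $gA_{k+1}$. In both trees the edges are the cosets $gA'_k$, the edge $gA_k'$ joining the vertex of $g$ to that of $gt$. A path in the Cayley graph projects to a path in the tree, which crosses the edge $gA'_k$ only along a $t$-edge with an endpoint in that coset. Therefore:
\begin{equation}\label{eq:separate}
\begin{gathered}
\text{if $gA_k'$ separates the vertices of $x,y\in G_{k+1}$ in $\mathcal T'_k$,}\\
\text{then every path from $x$ to $y$ in $G_{k+1}$ meets $gA'_k$.}
\end{gathered}
\end{equation}

\subsection{Fixing constants}

Let $k\ge1$. The action of $G_k$ on $\mathcal T_k$ has finite edge stabilisers, $t$ is loxodromic, and $G_k$ is not virtually cyclic. So the action is non-elementary. By \cite[Theorem 1.1]{MT}, simple random walk converges almost surely to an end of $\mathcal T_k$, and the law of this end has no atoms. Hence two independent walks converge to distinct ends. Also, simple random walk on $\mathcal L$ is transient. So there are $R_k\geq 1$ and $T_k$, depending only on $G_k$ and the earlier choices, such that with probability at least $1-1/k$ both of the following hold:
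\begin{itemize}
\item[(a)] the vertices of $w_{T_k}$ and $z_{T_k}$ are separated in $\mathcal T_k$ by an edge $gA'_k\subseteq B(R_k)$;
\item[(b)] for all $n\ge T_k$, the images of $w_n$ and $z_n$ in $\mathcal L$ have length greater than $kR_k$.
\end{itemize}
We take $T_k>T_{k-1}$, with $T_0=0$. Only now do we choose $\rho_k$, for every $k\geq0$, requiring that
$$\rho_k> 2f(D_k)+f(T_k)+2T_k+D_k.$$

\subsection{Divergence}

\begin{proof}[Proof of Theorem \ref{thm:amenable}]
(1) Since $|A_k|\ge2^{k+1}$, we have $D_k\to\infty$. Given $r\ge D_0$, choose $k$ with $D_k\le r<D_{k+1}$. Consider a path in $G$ from $t^{-i}$ to $t^j$ of length $\ell<f(r)$. Projecting to $\Z$ shows that $i+j\le\ell$. So, together with the segment of $\langle t\rangle$, the path forms a loop of length at most $2\ell\le\rho_{k+1}$. It therefore lifts to a path from $t^{-i}$ to $t^j$ in $G_{k+1}$. The edge $A'_k$ lies on the axis of $t$ in $\mathcal T_k'$ and separates the vertices of these two points. By \eqref{eq:separate} the path meets $B(D_k)\subseteq B(r)$.

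(2) Use the same increments for the walks on all the groups. Let $T_k\le n<T_{k+1}$ with $k>1/\delta$, and suppose that (a) and (b) hold.

The ball of radius $T_k$ in $G_k$ projects to a finite subtree of $\mathcal T_k$. Since $\rho_k\ge T_k+D_k$, distinct edges of this subtree have distinct images in $\mathcal T_k'$, so the subtree embeds in $\mathcal T_k'$. By (a), the vertices of $w_{T_k}$ and $z_{T_k}$ are then separated in $\mathcal T'_k$ by an edge whose coset lies in $B(R_k)$. By (b), neither walk visits this coset from time $T_k$ on. So the same edge separates the vertices of $w_n$ and $z_n$.

A path in $G$ from $w_n$ to $z_n$ of length less than $f(n)$ forms, together with the two trajectories, a loop of length at most $f(T_{k+1})+2T_{k+1}\le\rho_{k+1}$. So it lifts to $G_{k+1}$, and by \eqref{eq:separate} it meets $B(R_k)$. By (b), we have $R_k<\delta\min\{|w_n|,|z_n|\}$ in $G$. Therefore
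$$\mathbb P\big[\dive(w_n,z_n,1;\delta)\ge f(n)\big]\ge1-1/k,$$
and $k\to\infty$ as $n\to\infty$.

Finally, the line $\langle t\rangle$ is a geodesic, since it projects isometrically to $\Z$. If $f$ is superlinear, then by (1) and translation invariance this geodesic has superlinear divergence at all scales, uniformly in the centre of the ball. By \cite[Theorem 1.5]{ACGH} it is Morse, and so all asymptotic cones of $G$ have cut points \cite[Proposition 3.24]{DMS}.
\end{proof}

\begin{thebibliography}{ACGH17}

\bibitem[AB08]{AB} P.~Abramenko and K.~Brown, \emph{Buildings: theory and applications}, Springer, 2008.

\bibitem[ACGH17]{ACGH} G.~Arzhantseva, C.~Cashen, D.~Gruber and D.~Hume, Characterizations of Morse quasi-geodesics via superlinear divergence and sublinear contraction, \emph{Doc. Math.} 22 (2017).

\bibitem[AZ26]{AZ} C.~Abbott and S.~Zbinden, Connections between the topology of the Morse boundary, the Morse local-to-global property and acylindrical hyperbolicity, arXiv:2605.11126.

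\bibitem[Bar03]{Bartholdi} L.~Bartholdi, A Wilson group of non-uniformly exponential growth, \emph{C. R. Math. Acad. Sci. Paris} 336 (2003).

\bibitem[BE12]{BE} L.~Bartholdi and A.~Erschler, Growth of permutational extensions, \emph{Invent. Math.} 189 (2012).

\bibitem[BGT12]{BGT} E.~Breuillard, B.~Green and T.~Tao, The structure of approximate groups, \emph{Publ. Math. IH\'ES} 116 (2012).

\bibitem[BH00]{BdlH} M.~Bucher and P.~de la Harpe, Free products with amalgamation and HNN-extensions of uniformly exponential growth, \emph{Math. Notes} 67 (2000).

\bibitem[CCHR23]{CCHR} K.~Chawla, I.~Choi, V.~He and K.~Rafi, Random walks on groups and superlinear divergent geodesics, arXiv:2310.18506.

\bibitem[Dav08]{Davis} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DMS10]{DMS} C.~Dru\c{t}u, S.~Mozes and M.~Sapir, Divergence in lattices in semisimple Lie groups and graphs of groups, \emph{Trans. Amer. Math. Soc.} 362 (2010).

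\bibitem[DS05]{DS} C.~Dru\c{t}u and M.~Sapir, Tree-graded spaces and asymptotic cones of groups, \emph{Topology} 44 (2005).

\bibitem[DSZ26]{DSZ} C.~Dru\c{t}u, D.~Spriano and S.~Zbinden, Weak rank rigidity for groups with a navigable path system, arXiv:2605.29837.

\bibitem[GS21]{GS21} A.~Goldsborough and A.~Sisto, Markov chains on hyperbolic-like groups and quasi-isometries, arXiv:2111.09837.

\bibitem[GS23]{GS} A.~Goldsborough and A.~Sisto, Random divergence of groups, arXiv:2303.09943.

\bibitem[Har00]{dlH} P.~de la Harpe, \emph{Topics in geometric group theory}, University of Chicago Press, 2000.

\bibitem[KP13]{KP} M.~Kassabov and I.~Pak, Groups of oscillating intermediate growth, \emph{Ann. of Math.} 177 (2013).

\bibitem[MT18]{MT} J.~Maher and G.~Tiozzo, Random walks on weakly hyperbolic groups, \emph{J. Reine Angew. Math.} 742 (2018).

\bibitem[OOS09]{OOS} A.~Olshanskii, D.~Osin and M.~Sapir, Lacunary hyperbolic groups, \emph{Geom. Topol.} 13 (2009).

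\bibitem[Sis16]{Sisto} A.~Sisto, Quasi-convexity of hyperbolically embedded subgroups, \emph{Math. Z.} 283 (2016).

\bibitem[SS26]{SS} R.~Sauer and E.~Schesler, preprint on groups of non-uniform exponential growth, 2026 (cited from memory).

\bibitem[Wil04]{Wilson} J.~S.~Wilson, On exponential growth and uniformly exponential growth for groups, \emph{Invent. Math.} 155 (2004).

\bibitem[Yan19]{Yang} W.~Yang, Statistically convex-cocompact actions of groups with contracting elements, \emph{Int. Math. Res. Not.} (2019).

\end{thebibliography}

\end{document}
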